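# Strong positive recurrence, exponential mixing and analyticity of the pressure for geodesic flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study equilibrium states of the geodesic flow on a noncompact negatively curved manifold. We prove that three properties are equivalent: a pressure gap at infinity, analyticity of the pressure, and exponential mixing. The equivalence holds for surfaces, for locally symmetric manifolds, and for manifolds of any dimension and any pinching whose limit set is the whole sphere. Geometric finiteness is not assumed.

## 1. Introduction

Throughout, $M=\Gamma\backslash X$ is a complete connected Riemannian manifold with universal cover $X$ and sectional curvature at most $-1$. We assume that the curvature tensor and each of its covariant derivatives are bounded. The group $\Gamma$ is nonelementary, but need not be finitely generated. Let $\Lambda\subset\partial X$ be its limit set, $g_t$ the geodesic flow on $T^1M$, and $\Omega$ the nonwandering set.

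A *potential* is a bounded Hölder function $F$ on $T^1M$. Its pressure $P(F)$ is the supremum of $h(m)+\int F\,dm$ over invariant probability measures, and a maximizing measure is an *equilibrium state*. The pressure at infinity $P_\infty(F)$ is the supremum of $\limsup\,(h(m_n)+\int F\,dm_n)$ over sequences of such measures tending vaguely to zero. The potential is *strongly positively recurrent* (SPR) if $P_\infty(F)<P(F)$. For potentials vanishing at infinity on geometrically finite manifolds, this is Velozo's definition [V]. Every SPR potential has an equilibrium state [GST].

**Theorem A.** *Let $F$ be a potential with an equilibrium state $m$. Consider the following properties.*

- *(i) $F$ is SPR.*
- *(ii) For every potential $G$, the function $t\mapsto P(F+tG)$ is real analytic near $0$.*
- *(iii) For every $\alpha\in(0,1]$ there are $C,c>0$ such that, for all bounded $\alpha$-Hölder functions $\psi_1,\psi_2$ and all $t\ge0$,*
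$$\Big|\int\psi_1\cdot\psi_2\circ g_t\,dm-\int\psi_1\,dm\int\psi_2\,dm\Big|\le Ce^{-ct}\|\psi_1\|_\alpha\|\psi_2\|_\alpha .$$

*Then (i) and (ii) are equivalent, and (iii) implies both. All three are equivalent in each of the following cases:*

- *(a) $\Lambda=\partial X$;*
- *(b) $\dim M=2$;*
- *(c) $M$ is locally symmetric.*

We do not prove (i)⇒(iii) outside these three cases. In that generality even topological mixing is an open problem [PPS, §8.1].

**Corollary B.** *If $M$ has finite volume, its geodesic flow is exponentially mixing for the Liouville measure.*

Theorem A also sharpens the description of the phase transitions in [V, Theorem 1], where $M$ can be taken hyperbolic. For $t>t_F$ the pressure $P(tF)$ is analytic and the equilibrium state mixes exponentially. An equilibrium state at $t=t_F$ never mixes exponentially.

### Previous results

*Pressure.* Velozo [V] proved differentiability at SPR potentials vanishing at infinity on geometrically finite manifolds, and noted that analyticity was not available. Analyticity was known for examples with an explicit coding [IRV]. Schapira–Tapie [ST] and Gouëzel–Schapira–Tapie [GST] developed the general SPR theory, obtaining finite Gibbs measures and exponential recurrence. In discrete time, SPR is known to give exponential mixing for Markov shifts [CS] and for diffeomorphisms [BCS].

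*Mixing when $\Omega$ is compact.* Exponential mixing is due to Dolgopyat [D] for Gibbs measures on closed surfaces, and to Liverani [L] for the Liouville measure in all dimensions. Stoyanov treats basic sets under regularity hypotheses in [S1], and all Gibbs measures on closed manifolds in the preprint [S2]. We do not use these results.

*Mixing when $\Omega$ is noncompact.* The strongest results known to us are those of Li–Pan [LP] and Khalil [K]. They treat the measure of maximal entropy on geometrically finite hyperbolic and locally symmetric manifolds, respectively. Theorem A allows variable curvature, geometrically infinite manifolds and arbitrary SPR potentials. It also shows that SPR is necessary.

### Method

We first show that a piece of the Patterson measure is exactly self-similar, with an exponential moment in the Riemannian distance (§3). This replaces a Markov coding. The construction adapts the subtraction scheme of Connell–Muchnik [CM]; see [LNP, Le] for convex cocompact versions.

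The main difficulty is that the flow is not conformal, so the distortion of cross ratios is not uniformly controlled. We prove a drift inequality which bounds it at most of the relevant scales (§6). Here we use the fast contraction of high derivatives, an idea familiar from Yomdin theory and from [TZ].

Cancellation (§8) follows Dolgopyat's method in the form of Dyatlov–Jin [DJ]. It needs no doubling property. The converse (§10) is modelled on Kendall's renewal theorem.

The positive constants $C,c$ may change from line to line.

## 2. Preliminaries

### Letters and words

Fix a hyperbolic element of $\Gamma$, with attracting and repelling points $\xi_+,\xi_-$, and a point $o$ on its axis. Write $|x|=d(o,x)$, $|\gamma|=|\gamma o|$, and
$$\rho(x,y)=\exp\big(-\tfrac12(|x|+|y|-d(x,y))\big).$$
The function $\rho$ extends continuously to $\overline X=X\cup\partial X$ and satisfies the triangle inequality [NS]. It is a metric on $\partial X$. We have $e^{-|x|}\le\rho(x,y)\le1$ and $\rho(\xi_+,\xi_-)=1$. Directly from the definition,
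$$\rho(\gamma x,\gamma y)=\frac{e^{-|\gamma|}\rho(x,y)}{\rho(x,\gamma^{-1}o)\rho(y,\gamma^{-1}o)},\qquad \rho(q,x)\rho(q,y)=e^{-|q|}\rho(x,y)\quad(q\in[x,y]).\tag{1}$$
The Busemann cocycle is
$$\tau(\gamma,\xi)=\lim_{x\to\xi}(|\gamma x|-|x|)=|\gamma|+2\log\rho(\gamma^{-1}o,\xi).$$

Put $r_0=1/100$ and $B=\overline B(o,3)$. Define subsets of $\overline X$ by
$$U^\pm=\{\rho(\cdot,\xi_\pm)<r_0\},\qquad W^\pm=\{\rho(\cdot,\xi_\mp)>3/4\},\qquad\Lambda^\pm=\overline{U^\pm\cap\Lambda}.$$
A *letter* is an element of
$$\mathcal A=\{a\in\Gamma:\ \rho(a^{\pm1}o,\xi_\pm)+e^{10-|a|}\le r_0\ \text{ for both signs}\}.$$
A *word* is a nonempty finite string of letters, and we use the same symbol for its product in $\Gamma$. Thus $|w|$ always denotes displacement.

The following facts hold, as do their *mirror images*, obtained by exchanging $+$ with $-$ and $w$ with $w^{-1}$.

- **(G1)** A word $w$ maps $W^+\cup B$ into $U^+$. On $W^+$ it multiplies $\rho$ by at most $2e^{-|w|}$. On $W^+\cap\partial X$, the functions $\tau(w,\cdot)-|w|$ are uniformly bounded and Lipschitz. For a letter $a$ we have $|a|>14$ and $|wa|\ge|w|+|a|-1$.
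- **(G2)** A geodesic from $\overline{U^-}$ to $W^+$ meets $B(o,2)$. A geodesic from $\overline{U^-}$ to $\overline{U^+}$ stays in $W^+$ after leaving $B$. A geodesic joining two points of $\overline{U^+}\cup\{o\}$ lies in $W^+$.
- **(G3)** If $z\in U^-$, $a\in\mathcal A$ and $q\in aB$, the ray from $z$ through $q$ ends at a point $\zeta$ with $\rho(\zeta,ao)\le e^{5-|a|}$. In particular $\zeta\in U^+$.
- **(G4)** For each $\varepsilon>0$ there is a finite set of letters, all with $e^{-|a|}<\varepsilon$, such that every point of $\Lambda^\pm$ is within $\varepsilon$ of one of the points $a^{\pm1}o$.

(G1) follows by induction from the first identity in (1). (G2) and (G3) follow from (1) and the triangle inequality. For example, the point $q\in[z,x]$ with $\rho(q,z)=\rho(q,x)$ satisfies $e^{-|q|}\ge\rho(z,x)/4$. For segments issuing from $o$, use that $\rho(\cdot,\xi_-)$ is nonincreasing along them. For (G4), take high powers of hyperbolic elements, whose pairs of fixed points are dense in $\Lambda\times\Lambda$.

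### Gibbs measures

Let $v(\xi,t)$ be the tangent vector at time $t$ to the geodesic from $o$ to $\xi$. In Hopf coordinates, $(\eta,\xi,u)$ is the vector tangent to the geodesic from $\eta$ to $\xi$ that lies on the strong stable manifold of $v(\xi,u)$. These coordinates are locally bi-Hölder, and $\gamma(\eta,\xi,u)=(\gamma\eta,\gamma\xi,u+\tau(\gamma,\xi))$.

For a potential $G$, let $\int_x^yG$ be its integral along $[x,y]$, and put
$$G(\gamma,\xi)=\lim_{x\to\xi}\Big(\int_{\gamma^{-1}o}^xG-\int_o^xG\Big).$$
We use two standard consequences of the exponential convergence of geodesics. Moving $x$ and $y$ a bounded distance changes $\int_x^yG$ by a bounded amount. Also, for some $\alpha>0$,
$$G(w,\cdot)-\int_o^{wo}G\quad\text{is bounded in }C^\alpha(W^+\cap\partial X),\text{ uniformly in the word }w.\tag{2}$$
(To compare two points at distance $e^{-T}$, cut the rays at distance $T/2$ beyond $o$.)

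Subtracting a constant, we always assume $P(F)=0$. We use the following known results. The first three are from [PPS, Chapters 3–6].

- **(P1)** $P(G)$ is the abscissa of convergence of $\sum_\gamma\exp\int_o^{\gamma o}(G-s)$.
- **(P2)** An equilibrium state $m$ of $F$ is unique and ergodic, and has support $\Omega$. Its lift is $D(\eta,\xi)\,d\sigma^-(\eta)\,d\sigma(\xi)\,du$. Here $D>0$ is locally Hölder, $\sigma^-$ and $\sigma$ are finite measures with support $\Lambda$, and $d\sigma(\gamma\xi)=e^{F(\gamma,\xi)}d\sigma(\xi)$.
- **(P3)** Let $O_r(\gamma)$ be the set of $\xi$ such that $[o,\xi)$ meets $\overline B(\gamma o,r)$. For large fixed $r$, we have $\sigma(O_r(\gamma))\asymp\exp\int_o^{\gamma o}F$.
- **(P4)** [GST, Theorems 1.4 and 1.6] An SPR potential has an equilibrium state. Conversely, let $F$ have an equilibrium state $m$, and let $K\subset M$ be a compact set whose interior meets a closed geodesic. If the set of vectors avoiding $T^1K$ during $[1,T]$ has $m$-measure $O(e^{-cT})$, then $F$ is SPR.

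## 3. A self-similar piece of the Patterson measure

In this section $F$ is SPR. Let $\mathcal O\subset T^1X$ be a neighbourhood of $v(\xi_+,0)$ that injects into $T^1M$. Take it so small that its vectors are based in $B(o,1)$ and have endpoints within $r_0/2$ of $\xi_\pm$. Fix a smooth function $\chi:T^1M\to[0,1]$, compactly supported in the image of $\mathcal O$ and positive at $v(\xi_+,0)$.

**Lemma 1.** *For every $\varepsilon>0$ there are $C,c>0$ such that*
$$\int e^{-\varepsilon\int_0^T\chi(v(\xi,t))\,dt}\,d\sigma(\xi)+\int e^{-\varepsilon\int_0^T\chi\circ g_t\,dt}\,dm\le Ce^{-cT}.$$

*Proof.* First, $P(F-\varepsilon\chi)<0$. Otherwise $F-\varepsilon\chi$ would be SPR, since it has the same pressure at infinity as $F$. Its equilibrium state $m'$ would then give $P(F)\ge\varepsilon\int\chi\,dm'>0$.

By (P2), there is a large $r$ such that $\sigma$-almost every ray from $o$ comes within distance $r$ of $\Gamma o$ at arbitrarily large times. At the first such time $t\ge T$, let the ray be within $r$ of $\gamma o$. Since $\chi$ vanishes on the ray between times $T$ and $t$, we have $\int_0^T\chi\ge\int_o^{\gamma o}\chi-C$. By (P3) and (P1), the first integral is at most
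$$C\sum_{|\gamma|\ge T-r}\exp\int_o^{\gamma o}(F-\varepsilon\chi)\le Ce^{-cT}.$$

The second integral tends to zero by ergodicity. By invariance, its derivative in $T$ is $-\varepsilon\int\chi\, e^{-\varepsilon\int_0^T\chi\circ g_t}dm$. By (P2), this is bounded in modulus by a constant times the first integral. ∎

Let $\nu=\varphi\sigma$, where $\varphi$ is the multiple of $\max(0,r_0-\rho(\cdot,\xi_+))$ that makes $\nu$ a probability measure. Its support is $\Lambda^+$.

**Proposition 2.** *There are $\varepsilon_0>0$ and a probability vector $(\mu_a)_{a\in\mathcal A}$, with every $\mu_a>0$, such that*
$$\nu=\sum_a\mu_a\,a_*\nu,\qquad\sum_a\mu_ae^{\varepsilon_0|a|}<\infty.$$

*Proof.* Let $U=U^+\cap\partial X$. The density of $a_*\nu$ with respect to $\sigma$ at $a\zeta$ is $\varphi(\zeta)e^{-F(a,\zeta)}$. Let $\varphi_a$ be this density divided by its maximum. It vanishes outside $aU$. By (2),
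$$|\varphi_a(\xi)-\varphi_a(\xi')|\le C\big(e^{|a|}\rho(\xi,\xi')\big)^\alpha,\qquad \varphi_a(a\zeta)\ge c_0>0\ \text{ if }\rho(\zeta,\xi_+)\le r_0/2.$$
By (G2), $aU\subset O_2(a)$. Since $\Gamma$ is discrete, each $\xi$ lies in at most $C_1$ of the sets $aU$ with $|a|$ in a given unit interval.

Order the letters by nondecreasing $|a|$. For a small $\varepsilon>0$, define recursively
$$\mathcal R_a=\varphi-\sum_{a'<a}c_{a'}\varphi_{a'},\qquad c_a=\varepsilon\inf_{aU}\mathcal R_a.$$
Step $a$ multiplies the remainder at $\xi$ by a factor in $[1-\varepsilon,1]$, and this factor is $1$ unless $\xi\in aU$. Since $\inf_{aU}\varphi>0$, every $c_a$ is positive. Moreover, for $a'<a$ and $\xi\in a'U$,
$$c_{a'}\le\varepsilon\mathcal R_{a'}(\xi)\le\varepsilon(1-\varepsilon)^{-C_1(|a|-|a'|+1)}\mathcal R_a(\xi).$$

Let $\xi,\xi'\in aU$, so that $\rho(\xi,\xi')\le e^{-|a|}$. Summing over those $a'<a$ for which $a'U$ contains $\xi$ or $\xi'$, we obtain
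$$|\mathcal R_a(\xi)-\mathcal R_a(\xi')|\le Ce^{-|a|}+C\varepsilon\sum_{j\ge0}(1-\varepsilon)^{-C_1(j+2)}e^{-\alpha j}\,\sup_{aU}\mathcal R_a.$$
Fix $\varepsilon$ so that the coefficient of the supremum is at most $1/2$. Then $c_a\ge\varepsilon(\frac12\mathcal R_a(\xi)-Ce^{-|a|})$ for $\xi\in aU$. Hence step $a$ multiplies the remainder at $\xi$ by at most $1-\varepsilon c_0/4$ whenever
$$\varphi_a(\xi)\ge c_0\quad\text{and}\quad\mathcal R_a(\xi)\ge4Ce^{-|a|}.\tag{3}$$

Suppose $v(\xi,t)\in\gamma\mathcal O$ with $t$ large. Then
$$\big||\gamma|-t\big|\le1,\quad\rho(\gamma o,\xi)\le Ce^{-t},\quad\rho(\gamma^{-1}o,\xi_-)\le\tfrac{r_0}2+Ce^{-t},\quad\rho(\gamma^{-1}\xi,\xi_+)\le\tfrac{r_0}2.$$
If also $\varphi(\xi)\ge C_2e^{-t}$, with $C_2$ a large constant, then $\gamma$ is a letter and $\varphi_\gamma(\xi)\ge c_0$.

Let $\mathcal R^T$ be the remainder after all letters with $|a|\le T+1$, and let $\delta>0$. If $T$ is large and $\mathcal R^T(\xi)\ge C_2e^{-\delta T}$, then every visit to a set $\gamma\mathcal O$ during $[\delta T,T]$ gives a letter satisfying (3). Each $\gamma$ accounts for time at most $2$. Therefore
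$$\mathcal R^T(\xi)\le C_2e^{-\delta T}+C\exp\Big(-c\int_{\delta T}^T\chi(v(\xi,t))\,dt\Big),$$
with $c$ independent of $\delta$. For small $\delta$, Lemma 1 shows that $\int\mathcal R^Td\sigma$ decays exponentially. Take $\mu_a=c_a\int\varphi_a\,d\sigma$. ∎

For a word $w$, let $\mu_w$ be the product of the weights of its letters. Let $x=(x_1,x_2,\dots)$ be a sequence of independent letters with law $\mu$, and put $Z_j=x_1\cdots x_j$. By (G1) and Proposition 2, the limit $\xi(x)=\lim Z_jo$ exists and has law $\nu$.

## 4. Equivalence of (i) and (ii)

Suppose $F$ is not SPR. For $\chi$ as above, $P(F+t\chi)\ge P_\infty(F)=0$, so $P(F+t\chi)=0$ for $t\le0$. But $P(F+t\chi)\ge t\int\chi\,dm$, and $\int\chi\,dm>0$. The pressure is therefore not differentiable at $0$.

Now let $F$ be SPR, let $G$ be a potential, and put $H=tG-s$. By (2) and Proposition 2, the operator
$$f\mapsto\sum_a\mu_ae^{H(a,\cdot)}f\circ a$$
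on $C^\alpha(\Lambda^+)$ is analytic in $(s,t)$ near $(0,0)$. At $(0,0)$, by (G1), its powers converge exponentially to $f\mapsto\nu(f)$. It therefore has a simple leading eigenvalue $\lambda(s,t)$, analytic near $(0,0)$, with
$$\partial_s\lambda(0,0)=-\sum_a\mu_a\int\tau(a,\cdot)\,d\nu<0.\tag{4}$$
For small real $s,t$, by (2),
$$\lambda(s,t)<1\iff\sum_w\mu_w\exp\int_o^{wo}H<\infty.$$
We compare this series with the one in (P1).

Distinct words representing the same $\gamma$ define disjoint cylinders, since $|wa|>|w|$. On these cylinders $\xi(x)\in O_2(\gamma)$. By (P3) their total weight is at most $C\exp\int_o^{\gamma o}F$. Thus $P(F+H)<0$ implies $\lambda<1$.

Conversely, suppose $\lambda<1$. The ray to $\xi(x)$ passes within distance $2$ of every $Z_jo$. With $Z_0$ the identity, this gives
$$c\sum_\gamma 1_{O_r(\gamma)}(\xi(x))\,e^{\int_o^{\gamma o}H}\le\int_0^\infty e^{\int_0^TH(v(\xi(x),u))\,du}\,dT\le C\sum_{j\ge0}e^{\int_o^{Z_jo}H}e^{\varepsilon_0|x_{j+1}|}.$$
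The right side has finite expectation. By (P3), the series $\sum\exp\int_o^{\gamma o}(F+H)$ converges when restricted to $\gamma o$ in the open set $\{\rho(\cdot,\xi_+)<r_0/2\}$. Finitely many translates of this set cover $\Lambda$, and hence cover all but finitely many points of $\Gamma o$. So the whole series converges, and $P(F+H)\le0$.

Thus $P(F+tG)$ is the solution $s$ of $\lambda(s,t)=1$. By (4) it is analytic in $t$. ∎

## 5. The mixed Hessian of the distance

In §§5–9, $F$ is SPR and one of (a), (b), (c) holds.

In case (c), we replace $X$ by its smallest $\Gamma$-invariant totally geodesic subspace, which carries all invariant probability measures. We rescale so that the maximal curvature is $-1$. The Zariski closure of $\Gamma$ then contains $\mathrm{Isom}^0(X)$, a standard consequence of the Karpelevich–Mostow theorem. Hence $\Lambda$ is Zariski dense in $\partial X$.

Let $\Theta_p(q)\in T_pX$ be the unit vector pointing from $p$ to $q$. For $d(p,q)\ge1$, put
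$$J(p,q)=\|\nabla\Theta_p(q)\|=\|d_pd_q\,d(p,q)\|=J(q,p).$$
Tensor norms are Hilbert–Schmidt norms. A prime denotes the derivative as $q$ moves radially away from $p$ at unit speed.

**Lemma 3.** *There is $\kappa\ge1$ such that $-\kappa J\le J'\le-J$, and $J\asymp1$ at distance $1$. For each $k\ge2$ there is a bounded, isometry-invariant function $J_k\ge J$ such that*
$$J_k\asymp\sum_{l=1}^k\|\nabla^l\Theta_p\|,\qquad J_k'\le0.$$
*If $q_t$ lies at distance $t$ beyond $q$ on the ray from $p$, then*
$$J_k(p,q_t)\le e^{-kt}J_k(p,q)+C_ke^{C_kt}\sum_{l=1}^{k-1}\|\nabla^l\Theta_p(q_t)\|.\tag{5}$$
*In cases (b) and (c), $J_2\le CJ$, so $\log J$ has bounded gradient in both variables.*

*Proof.* Let $r=d(p,\cdot)$, $\mathbf n=\nabla r$ and $\mathcal H=\nabla\mathbf n$. For $r\ge1$, Hessian comparison places the eigenvalues of $\mathcal H$ on $\mathbf n^\perp$ in an interval $[1,\kappa]$. At $r=1$, bounded geometry bounds all derivatives of $r$ and $\Theta_p$, and bounds $J$ from below.

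The function $f=\Theta_p$ satisfies $\mathbf nf=0$. Differentiating $l$ times and commuting derivatives gives
$$\nabla_{\mathbf n}\nabla^lf=-\sum_{i=1}^l\nabla^lf(\cdot,\dots,\underbrace{\mathcal H\,\cdot}_{i},\dots,\cdot)+O\Big(\sum_{1\le j<l}\|\nabla^jf\|\Big).$$
Differentiating $l-1$ times shows that $\nabla^lf$, with $\mathbf n$ in any one slot, is bounded by the same error term.

The implied constants involve derivatives of the curvature and of $r$. To bound the latter, differentiate $|\nabla r|^2=1$. This gives the same two formulas for $f=r$ and $l\ge3$, with errors polynomial in lower derivatives. As $\mathcal H\ge1$ on $\mathbf n^\perp$, induction on $l$ bounds $\nabla^lr$ on $\{r\ge1\}$.

Let $u_l$ be the norm of the restriction of $\nabla^l\Theta_p$ to $\mathbf n^\perp$. Then $u_1=J$ and
$$-\kappa l\,u_l-C\sum_{1\le j<l}u_j\le u_l'\le-l\,u_l+C\sum_{1\le j<l}u_j.$$
Set $J_k=\sum_{l=1}^k\varepsilon^{l-1}u_l$, with $\varepsilon$ small depending on $k$. Then $J_k'\le0$ and $J_k'\le-kJ_k+C\sum_{l<k}u_l$. The last sum has bounded logarithmic derivative, and (5) follows.

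In case (b), $\mathcal H$ is a scalar on $\mathbf n^\perp$, so $(u_2/u_1)'\le-u_2/u_1+C$. In case (c), $u_1\asymp e^{-r}$ and $u_2'\le-2u_2+Cu_1$. In both cases $u_2\le Cu_1$. ∎

Let $z\in U^-\cap X$ and $x\in W^+\cap X$. By (G2) there is $q\in[z,x]\cap B(o,2)$, and Lemma 3 gives
$$e^{-\kappa(|x|+2)}J(z,q)\le J(z,x)\le e^{2-|x|}J(z,q),\qquad J_k(z,x)\le J_k(z,q).\tag{6}$$
For a word $w$ and a letter $a$, put
$$N(w)=\max_{p,q\in B}J(p,wq),\qquad\theta_a=e^{5-|a|}\le e^{-9}.$$
Then $N(w)\le Ce^{-|w|}$. By (6) and its mirror image,
$$N(wa),\,N(aw)\le\theta_aN(w),\qquad J(p,wq)\le Ce^{-|p|-|q|}N(w),\tag{7}$$
where the last bound holds for points $p\in W^-\cup B$ and $q\in W^+\cup B$ of $X$.

Define the cross ratio
$$\Delta_w(y,y';x,x')=d(y,wx)-d(y,wx')-d(y',wx)+d(y',wx'),$$
extended continuously to boundary points. It is the integral of the mixed Hessian over $[y,y']\times[x,x']$. The triangle inequality for $d$ gives $\int_{[x,x']}e^{-|q|}\,dq\le2\rho(x,x')$. So (G2) and (7) give a constant $C_0\ge1$ such that
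$$|\Delta_w(y,y';x,x')|\le C_0N(w)\,\rho(y,y')\,\rho(x,x')\tag{8}$$
for $y,y'\in\overline{U^-}\cup\{o\}$ and $x,x'\in\overline{U^+}\cup\{o\}$.

Let $\|\Delta_w\|$ be the maximum of $|\Delta_w|$ over $y,y'\in\Lambda^-$ and $x,x'\in\Lambda^+$. We shall show that $\|\Delta_w\|\asymp N(w)$ for sufficiently many words.

## 6. Bounded distortion at most scales

Fix a letter $a_0$. For $\Pi=B$ or $\Pi=\Pi_0:=\{a_0^{-1}o\}$, define
$$S_\Pi(w)=\max_{p\in\Pi,\,q\in B}J_k(p,wq),\qquad I_\Pi(w)=\inf_{x\in U^+\cap X}e^{\kappa|x|}\max_{p\in\Pi}J(p,wx).$$
Write $S=S_B$ and $I=I_B$. Their mirror images are
$$S^*(w)=\max_{p,q\in B}J_k(wq,p),\qquad I^*(w)=\inf_{y\in U^-\cap X}e^{\kappa|y|}\max_{q\in B}J(y,wq).$$
The definitions, Lemma 3 and (6) give
$$\begin{gathered}S_\Pi(wa)\le S_\Pi(w)\le C_k,\qquad I_\Pi(wa)\ge e^{-\kappa|a|}I_\Pi(w),\qquad I_\Pi(w)\ge ce^{-\kappa|w|},\\ I(aw)\le\theta_aI(w),\qquad I,\,I^*\le CN,\qquad N\le S,\,S^*.\end{gathered}\tag{9}$$

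Call $w$ *$Q$-regular* if
$$\max\{S(w),S^*(w)\}\le Q\min\{I(w),\,J(a_0^{-1}o,wa_0o)\}.$$
In cases (b) and (c), Lemma 3 and (6) show that every word is $Q$-regular, for $k=2$ and a fixed $Q$. In case (a) we use the following drift inequality.

**Lemma 4.** *Assume (a), and let $R=S_\Pi/I_\Pi$. Given $K>0$, for every sufficiently large $k$ there are $\beta,Q_0>0$ such that, for all words $w$,*
$$\sum_a\mu_a\,R(wa)^\beta\,1_{\{R(wa)>Q_0\}}\le e^{-\beta K}R(w)^\beta.$$

*Proof.* By (9), we always have $R(wa)\le e^{\kappa|a|}R(w)$. Put
$$N_0=\max_{p\in\Pi,\,q\in B}J(p,wa_0q).$$
For such $p,q$, the segment $[w^{-1}p,a_0q]$ meets $B(o,2)$ at a point whose distance from $a_0q$ is between $1$ and $|a_0|+5$. Apply (5) from that point. By interpolation between the $C^0$ and $C^{k-1}$ norms of $d(\Theta_p\circ wa_0)$ on the fixed ball $B$, the last term of (5) is at most $e^{-k}S_\Pi(wa_0)+C_k'N_0$. Thus
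$$S_\Pi(wa_0)\le2e^{-k}S_\Pi(w)+C_k'N_0.$$

*Case 1: $C_k'N_0\le e^{-k}S_\Pi(w)$.* Then $R(wa_0)\le3e^{\kappa|a_0|-k}R(w)$. The sum in the lemma is at most $R(w)^\beta$ times
$$\sum_{a\ne a_0}\mu_ae^{\beta\kappa|a|}+\mu_{a_0}\big(3e^{\kappa|a_0|-k}\big)^\beta.$$
At $\beta=0$ this equals $1$ and has derivative $\kappa\sum\mu_a|a|-\mu_{a_0}(k-\log3)$. Fix $k$ so large that this derivative is less than $-K$. The required bound then holds for all small $\beta$.

*Case 2: $N_0>\delta S_\Pi(w)$, where $\delta=e^{-k}/C_k'$.* Let $p,q$ attain $N_0$, and put $z=w^{-1}p$. The ray from $z$ through $a_0q$ passes through a point $q_0\in B(o,2)$ with $J(z,q_0)\ge\delta S_\Pi(w)$. By (G3) it ends at a point $\zeta\in U^+$. By (a), $\zeta\in\Lambda^+$.

The function $J(z,\cdot)$ is $C_kS_\Pi(w)$-Lipschitz on $B$. It is therefore at least $\delta S_\Pi(w)/2$ on a ball $B(q_0,r)$, where $r\in(0,1)$ is independent of $w$. If $\rho(x,\zeta)$ is small enough in terms of $r$, then $[z,x]$ meets this ball.

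By (G4) there is consequently a letter $a$, in a finite set $\mathcal A_1$ independent of $w$, such that $[z,ax]$ meets $B(q_0,r)$ for every $x\in U^+\cap X$. Lemma 3 gives
$$I_\Pi(wa)\ge\tfrac12\delta e^{-\kappa(|a|+3)}S_\Pi(w).$$
Thus $R(wa)\le Q_0$ for a constant $Q_0$, and this letter contributes nothing to the sum. The sum is at most
$$R(w)^\beta\Big(\sum_a\mu_ae^{\beta\kappa|a|}-\min_{a\in\mathcal A_1}\mu_a\Big),$$
which is at most $e^{-\beta K}R(w)^\beta$ for small $\beta$. ∎

Let $y_1,y_2,\dots$ be further independent letters with law $\mu$. Put $Y_i=y_i\cdots y_1$, $w_{ij}=Y_iZ_j$, and $\ell=\sum\mu_a|a|$. A *chain* is a sequence of pairs $(i,j)$ with $i$ strictly increasing and $j$ strictly decreasing. "With high probability" means outside an event of probability at most $Ce^{-cn}$. By Proposition 2, Cramér's large deviation bound applies to the displacements of the letters.

**Lemma 5.** *For $c_1,\varepsilon\in(0,1)$ there are $k,Q$ such that, with high probability, every chain in $[c_1n,n]^2$ contains at most $6\varepsilon n$ pairs for which $w_{ij}$ is not $Q$-regular.*

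*Proof.* We may assume (a). Suppose the three ratios $S/I$, $S^*/I^*$ and $S_{\Pi_0}/I_{\Pi_0}$ are bounded at $w$. By (9), the quantities $S,S^*,I,I^*,N$ are then comparable, and
$$I^*\le CS_{\Pi_0}\le CI_{\Pi_0}\le CJ(a_0^{-1}o,wa_0o).$$
So $w$ is regular. It therefore suffices to bound each ratio outside $2\varepsilon n$ pairs. Lemma 4 used only the positivity and the exponential moment of $\mu$, so its mirror image also holds. Hence it is enough to treat $R=S_\Pi/I_\Pi$.

Apply Lemma 4 with $K=3\kappa\ell/c_1$, and condition on all the $y_i$. Iteration gives
$$\mathbb P\big(R(w_{it})>Q_0\text{ for }j'<t\le j\ \big|\ x_1,\dots,x_{j'}\big)\le e^{-\beta K(j-j')}\big(R(w_{ij'})/Q_0\big)^\beta.\tag{10}$$
With high probability, $R(w_{i0})\le Ce^{2\kappa\ell n}$ for all $i\le n$. By (10), with high probability each $i\le n$ then has some $j\le c_1n$ with $R(w_{ij})\le Q_0$.

For $(i,j)\in[c_1n,n]^2$, let $j'\le j$ be the last index with $R(w_{ij'})\le Q_0$. Call the pair *long* if $j-j'\ge L$, where $L$ is a large constant.

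Suppose a chain has more than $\varepsilon n$ long pairs. Select the long pair with largest $j$. Next select the one with largest second coordinate not exceeding its $j'$, and continue. The selected intervals $(j',j]$ are disjoint and cover the second coordinates of all the long pairs. Their total length is thus at least $\varepsilon n$, and there are at most $n/L$ of them.

Each coordinate of the selected triples $(i,j',j)$ is strictly monotone. The list of triples is therefore determined by three subsets of $\{0,\dots,n\}$ of size at most $n/L$. For large $L$, the number of possible lists is at most $Ce^{\beta K\varepsilon n/2}$. Applying (10) to the intervals from left to right, each list occurs with probability at most $e^{-\beta K\varepsilon n}$. So, with high probability, no chain has more than $\varepsilon n$ long pairs.

Finally, for large $L'$, with high probability at most $\varepsilon n/L$ of the letters $x_1,\dots,x_n$ have displacement greater than $L'$. All but $\varepsilon n$ of the remaining pairs in a chain then satisfy $R(w_{ij})\le Q_0e^{\kappa LL'}$. ∎

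## 7. Lower bounds for cross ratios

**Lemma 6.** *For fixed $k,Q$ there is $c>0$ such that $\|\Delta_w\|\ge cN(w)$ for every $Q$-regular word $w$ with $|w|$ sufficiently large.*

*Proof.* Otherwise there are $Q$-regular words $w_n$ with $|w_n|\to\infty$ and $\|\Delta_{w_n}\|/N(w_n)\to0$. By regularity and (9), the tensors
$$A_n(p,q)=d_pd_q\big[d(p,w_nq)\big]/N(w_n)$$
are uniformly bounded and Lipschitz on $B\times B$. Pass to a subsequence so that $A_n\to A$ uniformly there and $w_n^{\pm1}o\to\zeta^\pm\in\partial X$.

Let $E^-$ be the set of interior points of $B$ on geodesics from $\Lambda^-$ to $\zeta^+$. Let $E^+$ be the set of interior points of $B$ on geodesics from $\zeta^-$ to $\Lambda^+$. For $l=1,2$, take $p_l\in E^-$ on $(\eta_l,\zeta^+)$ and $q_l\in E^+$ on $(\zeta^-,\xi_l)$.

The ratio $\Delta_{w_n}(\eta_1,\eta_2;\xi_1,\xi_2)/N(w_n)$ is the integral of $A_n$ over the product of the broken geodesics
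$$\eta_1\to p_1\to p_2\to\eta_2,\qquad\xi_1\to q_1\to q_2\to\xi_2.$$
By (G2) and (7), the integrand is dominated by $Ce^{-|p|-|q|}$. In its second argument, $A_n(p,q)$ annihilates the direction of $[w_n^{-1}p,q]$. For $q\in[q_l,\xi_l)$, this direction converges to the tangent of that ray. The same holds in the first argument. By dominated convergence, the infinite rays contribute nothing in the limit. Hence
$$\int_{[p_1,p_2]}\int_{[q_1,q_2]}A=0.$$

Let $T_p$ be the linear span of the tangent cone of $E^-$ at $p$, and define $T_q$ in the same way for $E^+$. Dividing by the two lengths and using continuity, we see that $A(p,q)$ vanishes on $T_p\times T_q$ for all $p\in E^-$ and $q\in E^+$. We contradict this in each case.

*Case (a).* The segment $[a_0^{-1}o,w_na_0o]$ contains points $p_n$ and $w_nq_n$ with $p_n,q_n\in B(o,2)$. Monotonicity of $J$ and regularity give $\|A_n(p_n,q_n)\|\ge1/Q$. So $A(p,q)\ne0$ at a limit point $(p,q)$. By (G3), the geodesic from $\zeta^+$ through $p$ ends in the open set $U^-$, and the geodesic from $\zeta^-$ through $q$ ends in $U^+$. Since $\Lambda=\partial X$, the sets $E^-$ and $E^+$ are neighbourhoods of $p$ and $q$. Thus $T_p$ and $T_q$ are the full tangent spaces, a contradiction.

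In the other two cases $A$ vanishes nowhere, by the last assertion of Lemma 3. Take $p\in E^-$ on $(\xi_-,\zeta^+)$ and $q\in E^+$ on $(\zeta^-,\xi_+)$.

*Case (b).* The points $\xi_\pm$ are not isolated in $\Lambda$. So $T_p$ and $T_q$ each contain a transverse direction as well as the geodesic direction. They are again the full tangent spaces.

*Case (c).* Use horospherical coordinates $\partial X\setminus\{\xi_-\}=\mathfrak v\oplus\mathfrak z$, with $\xi_+=0$. Here $\mathfrak v$ is the fibre at $\xi_+$ of the isometry-invariant horizontal distribution, and $\mathfrak z=0$ in constant curvature. The hyperbolic element chosen in §2 acts by $(v,z)\mapsto(\lambda Ov,\lambda^2O'z)$, where $0<\lambda<1$ and $O,O'$ are orthogonal.

Iterating along a subsequence with $O^n\to1$ shows that the tangent cone of $\Lambda^+$ at $\xi_+$ contains $(v,0)$ whenever $(v,z)\in\Lambda$. By Zariski density these vectors span $\mathfrak v$. Hence $T_q$ contains the curvature $-1$ eigenspace of the Jacobi operator of $(\zeta^-,\xi_+)$. The same argument applies to $T_p$. At distance $r$, the mixed Hessian has singular value $1/\sinh r$ on these eigenspaces and $2/\sinh 2r$ on the remaining normal directions. So $A(p,q)$ is nonzero on $T_p\times T_q$. ∎

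**Proposition 7.** *There are $Q_1\ge1$ and $c>0$ with the following property. Let $\delta$ be small and $n=\lceil\log(1/\delta)\rceil$. With high probability there is a chain of at least $cn$ pairs in $[1,n]^2$ satisfying*
$$N(w_{ij})\le Q_1\delta,\qquad\|\Delta_{w_{ij}}\|\ge\delta/Q_1.$$

*Proof.* Let $c_1=1/(16\kappa\ell)$. With high probability, $|w_{ij}|\le n/(2\kappa)$ for all $i,j\le2c_1n$. For these pairs, (9) gives $I(w_{ij})>\delta$. On the other hand, $I(w_{in})\le Ce^{-13n}\le\delta$.

For $i\in[c_1n,2c_1n]$, let $j(i)$ be the first $j$ with $I(w_{ij})\le\delta$. Then $2c_1n<j(i)\le n$. By (9), $j(i)$ is nonincreasing in $i$, and
$$\delta e^{-\kappa|x_j|}\le I(w_{ij})\le\delta\qquad\text{for }j=j(i).$$
Since $I(aw)\le e^{-1}I(w)$, at most $1+\kappa|x_j|$ indices $i$ have $j(i)=j$. For a large constant $L$, with high probability,
$$\sum_{j\le n}(1+\kappa|x_j|)\,1_{\{|x_j|>L\}}\le c_1n/2.$$
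So $j(i)$ takes at least $c_2n$ distinct values with $|x_j|\le L$, for some $c_2>0$. Choosing one $i$ for each value gives a chain on which $I(w_{ij})\asymp\delta$.

The function $I$, and hence $c_2$, does not depend on $k$. By Lemma 5 with $\varepsilon=c_2/12$, with high probability at least half of these words are regular. For them $N\asymp I\asymp\delta$, and Lemma 6 applies. ∎

## 8. Cancellation

**Proposition 8.** *There is $c>0$ such that, for large $|b|$, every integer $n'\ge2\log|b|$ and every $g:\mathcal A^{n'}\to\mathbb C$ with $|g|\le1$,*
$$\int\Big|\sum_{w\in\mathcal A^{n'}}\mu_w\,g(w)\,e^{-\mathrm ib\tau(w,\xi)}\Big|^2d\nu(\xi)\le|b|^{-c}.$$

*Proof.* Put $\delta=1/(C_0Q_1|b|)$ and $\varepsilon_1=1/(C_0Q_1^2)$. Then $n=\lceil\log(1/\delta)\rceil<n'$. Call a pair of words $(Y,Z)$ *critical* if
$$C_0|b|N(YZ)\le1,\qquad|b|\,\|\Delta_{YZ}\|\ge\varepsilon_1.$$
The pairs $(Y_i,Z_j)$ supplied by Proposition 7 are critical.

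By (8) and (G4), there is a finite set of letters $\mathcal A_*$, independent of $b$, with two properties. First, $\theta_a\le\varepsilon_1/100$ for $a\in\mathcal A_*$. Second, for each critical pair there are $a_1,a_2,v_1,v_2\in\mathcal A_*$ with
$$\varepsilon_1/2\le\big|b\,\Delta_{YZ}(a_1^{-1}o,a_2^{-1}o;v_1\xi,v_2\xi')\big|\le1\qquad\text{for all }\xi,\xi'\in\Lambda^+.\tag{11}$$
Let $\mu_*=\min_{\mathcal A_*}\mu_a$.

Define functions on $\mathcal A^{\mathbb N}$ by descending induction on the number of letters of $Y$. For $Y\in\mathcal A^{n'}$ put $f_Y=g(Y)$. For shorter $Y$, including the empty string, put
$$f_Y=\sum_a\mu_az_a,\qquad z_a(x)=e^{-\mathrm ib\tau(a,Y\xi(x))}f_{aY}(x).$$
By the cocycle identity, the integral to be bounded is $\mathbb E|f_\emptyset|^2$.

For a word $Y$ and $x\ne x'$, let $d_Y(x,x')=C_0|b|N(YZ)$, where $Z$ is the longest common prefix of $x$ and $x'$, possibly empty. Put $d_Y(x,x)=0$. By (7), and by (8) with $y=a^{-1}o$ and $y'=o$,
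$$d_{aY}\le\theta_ad_Y,\qquad|b|\,\big|\tau(a,Y\xi(x))-\tau(a,Y\xi(x'))\big|\le d_Y(x,x').\tag{12}$$

**Majorants.** We construct functions $H_Y\ge|f_Y|$ such that
$$d_Y(x,x')<\varepsilon_1\ \Longrightarrow\ H_Y(x)=H_Y(x')\ \text{ and }\ |f_Y(x)-f_Y(x')|\le2H_Y(x)\,d_Y(x,x').\tag{13}$$
Start with $H_Y=1$ for $Y\in\mathcal A^{n'}$. Given the functions $H_{aY}$, put $\bar H^2=\sum\mu_aH_{aY}^2$, so that $|f_Y|\le\bar H$. Let $\varepsilon_2>0$ be small in terms of $\varepsilon_1$ and $\mu_*$.

We claim that for each critical pair $(Y,Z)$ there is a letter $v=v(Y,Z)\in\{v_1,v_2\}$ such that $|f_Y|^2\le(1-\varepsilon_2)\bar H^2$ on the cylinder $[Zv]$.

Suppose instead that this inequality fails both at some $x\in[Zv_1]$ and at some $x'\in[Zv_2]$. We have the identity
$$\bar H^2-|f_Y|^2=\sum_a\mu_a\big(H_{aY}^2-|z_a|^2\big)+\sum_a\mu_a|z_a-f_Y|^2,$$
in which every term on the right is nonnegative. For small $\varepsilon_2$ it follows that, at both points and for $l=1,2$,
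$$H_{a_lY}\le2|z_{a_l}|,\qquad|z_{a_l}/f_Y-1|\le\varepsilon_1/25.$$
Also $d_{a_lY}(x,x')\le\varepsilon_1/100$, so (13) gives $|f_{a_lY}(x')/f_{a_lY}(x)-1|\le\varepsilon_1/25$. Now
$$\frac{z_{a_1}(x)\,z_{a_2}(x')}{z_{a_2}(x)\,z_{a_1}(x')}\cdot\frac{f_{a_1Y}(x')}{f_{a_1Y}(x)}\cdot\frac{f_{a_2Y}(x)}{f_{a_2Y}(x')}=e^{-\mathrm ib\Delta},$$
where $\Delta$ is a cross ratio as in (11). The left side has argument at most $\varepsilon_1/4$ in modulus. This contradicts (11) and proves the claim.

Let $E_Y$ be the union of the cylinders $[Z\,v(Y,Z)]$ over all $Z$ such that $(Y,Z)$ is critical. Define
$$H_Y^2=(1-\varepsilon_21_{E_Y})\,\bar H^2.$$
By the claim, $|f_Y|\le H_Y$.

To check (13), suppose $d_Y(x,x')<\varepsilon_1$. By (8), a critical pair has $C_0|b|N(YZ)\ge\varepsilon_1$. So if $x\in[Z\,v(Y,Z)]$, the common prefix of $x$ and $x'$ is strictly longer than $Z$, and $x'$ lies in the same cylinder. Together with the inductive hypothesis, this gives $H_Y(x)=H_Y(x')$. Moreover, by (12),
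$$|f_Y(x)-f_Y(x')|\le\sum_a\mu_a(1+2\theta_a)H_{aY}(x)\,d_Y(x,x')\le2H_Y(x)\,d_Y(x,x').$$
This completes the construction. Unwinding it gives
$$\mathbb E|f_\emptyset|^2\le\mathbb E\prod_{i=1}^n\big(1-\varepsilon_21_{E_{Y_i}}(x)\big),\tag{14}$$
where the last expectation is over both $x$ and $y$.

**Counting the gains.** Fix $y$ and reveal $x_1,x_2,\dots$ in order. At time $j\le n$, look for an unused index $i\le n$ such that $(Y_i,Z_j)$ is critical. If there is one, use the least, and call this a *trial*. The trial *succeeds* if $x_{j+1}=v(Y_i,Z_j)$. This has conditional probability at least $\mu_*$.

If there are $T$ trials and $T'$ successes, it follows that
$$\mathbb E\big[(1-\varepsilon_2)^{T'}(1-\varepsilon_2\mu_*)^{-T}\big]\le1.$$
The product in (14) is at most $(1-\varepsilon_2)^{T'}$. Every critical pair of indices in $[1,n]^2$ shares a coordinate with some trial. Hence $T$ is at least half the size of any chain of critical pairs, and Proposition 7 gives $T\ge cn$ with high probability. So (14) is at most $Ce^{-cn}+(1-\varepsilon_2\mu_*)^{cn}$. ∎

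## 9. Proof that (i) implies (iii)

We may decrease $\alpha$ so that $D$ and the Hopf coordinates have the Hölder regularity needed below. On $C^\alpha(\Lambda^+)$ define
$$L_sf(\xi)=\sum_a\mu_ae^{-s\tau(a,\xi)}f(a\xi).$$
This is holomorphic in $s$ for $\operatorname{Re}s>-\varepsilon_0$.

**Lemma 9.** *In some strip $|\operatorname{Re}s|\le\varepsilon$, the operator $(1-L_s)^{-1}$ is holomorphic except for a simple pole at $0$. Its norm is at most $|s|^C$ for large $|s|$.*

*Proof.* Write $|f|_\alpha$ for the Hölder seminorm. By (G1),
$$|L_{\mathrm ib}^nf|_\alpha\le C|b|\,\|f\|_\infty+e^{-\alpha n}|f|_\alpha,\qquad\|L_0^nf-\nu(f)\|_\infty\le e^{-\alpha n}|f|_\alpha.\tag{15}$$

Let $|b|$ be large, $n=\lceil(2/\alpha)\log|b|\rceil$, and $\|f\|_{(b)}=\|f\|_\infty+|f|_\alpha/|b|$. Suppose $\|f\|_{(b)}\le1$. For $w\in\mathcal A^n$, we have $f(w\xi)=f(w\xi_+)+O(|b|^{-1})$. Proposition 8 therefore gives $\nu(|L_{\mathrm ib}^nf|)\le C|b|^{-c}$. By (15),
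$$\|L_{\mathrm ib}^{2n}f\|_\infty\le\big\|L_0^n|L_{\mathrm ib}^nf|\big\|_\infty\le C|b|^{-c},\qquad\text{and then}\qquad\|L_{\mathrm ib}^{3n}f\|_{(b)}\le C|b|^{-c}.$$

On a small disc of fixed radius about $\mathrm ib$ we have $\|L_s\|_{(b)}\le C$, so $\|L_s^j\|_{(b)}\le|b|^C$ for $j\le3n$. On the vertical diameter of the disc, the argument above gives $\|L_s^{3n}\|_{(b)}\le C|b|^{-c}$. By the two-constants theorem on each half-disc, $\|L_s^{3n}\|_{(b)}\le1/2$ on a smaller disc whose radius is independent of $b$. This proves the assertion for large $|s|$.

For every real $b$, (15) and Hennion's theorem show that $L_{\mathrm ib}$ has essential spectral radius less than $1$. Suppose $L_{\mathrm ib}f=f\ne0$. Then $|f|\le L_0^n|f|\to\nu(|f|)$, so $|f|$ is constant. It follows that $e^{-\mathrm ib\tau(a,\xi)}f(a\xi)=f(\xi)$ for all $a$ and $\xi$. Hence $L_{\mathrm ijb}f^j=f^j$ for all $j\ge1$, which forces $b=0$. At $0$ the pole is simple, by (4). Compactness now gives the strip. ∎

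**Equidistribution.** Let $\|\psi_2\|_\alpha\le1$. Put $\Psi(\xi,t)=\psi_2(v(\xi,t))$ for $t\ge0$, and $\Psi(\xi,t)=0$ for $t<0$. For $f\in C^\alpha(\Lambda^+)$ set
$$\Xi_f(t)=\int f(\xi)\Psi(\xi,t)\,d\nu(\xi).$$
The rays from $o$ and from $a^{-1}o$ to $\xi$ converge exponentially. Hence the error
$$e_a(\xi,t)=\Psi(a\xi,t)-\Psi(\xi,t-\tau(a,\xi))$$
satisfies $|e_a(\xi,t)|\le C\min(1,e^{-\alpha(t-|a|)})$. Taking Laplace transforms in $t$ and using Proposition 2, we get, for $\operatorname{Re}s>0$,
$$\widehat\Xi_f(s)-\widehat\Xi_{L_sf}(s)=\sum_a\mu_a\int f(a\xi)\,\hat e_a(\xi,s)\,d\nu(\xi)=:\mathcal E_s(f).$$
After decreasing $\varepsilon$, the functional $\mathcal E_s$ is holomorphic and uniformly bounded for $\operatorname{Re}s\ge-\varepsilon$. So $\widehat\Xi_f(s)=\mathcal E_s((1-L_s)^{-1}f)$ extends to the strip of Lemma 9, with polynomial growth and at most a simple pole at $0$.

Convolve $\Xi_f$ with a smooth approximate identity of width $r<1$. For $t\ge1$ this changes it by $O(r^\alpha\|f\|_\infty)$. Shifting the inversion contour to $\operatorname{Re}s=-\varepsilon$ gives
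$$\Xi_f(t)=\operatorname{Res}_0\widehat\Xi_f+O\big((r^\alpha+r^{-C}e^{-\varepsilon t})\|f\|_\alpha\big).$$
Choosing $r=e^{-ct}$ with $c$ small shows that $\Xi_f(t)$ converges exponentially fast.

**Local mixing.** Let $\psi_1$ be supported in $\operatorname{supp}\chi$, and lift it to $\mathcal O$. By (P2) and contraction along strong stable manifolds,
$$\int\psi_1\cdot\psi_2\circ g_t\,dm=\int\Xi_{f_u}(t+u)\,du+O(e^{-\alpha t}\|\psi_1\|_\infty),$$
where $u$ ranges over a bounded interval and
$$f_u(\xi)=\varphi(\xi)^{-1}\int\psi_1(\eta,\xi,u)D(\eta,\xi)\,d\sigma^-(\eta).$$
Since $\varphi$ is bounded below on the relevant set, $f_u$ is Hölder with norm at most $C\|\psi_1\|_\alpha$. So the correlation converges with error $O(e^{-ct}\|\psi_1\|_\alpha)$. By ergodicity, its limit is $m(\psi_1)m(\psi_2)$.

**General observables.** Assume $m(\psi_2)=0$, and use the identity
$$1=\int_0^T\chi\circ g_u\;e^{-\int_0^u\chi\circ g_r\,dr}\,du+e^{-\int_0^T\chi\circ g_r\,dr}.$$
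The function $\psi_1^u=(\psi_1\circ g_{-u})\,\chi\,e^{-\int_{-u}^0\chi\circ g_r\,dr}$ is supported in $\operatorname{supp}\chi$ and has norm at most $Ce^{Cu}\|\psi_1\|_\alpha$. For $T\le t$, invariance, Lemma 1 and local mixing give
$$\begin{aligned}\Big|\int\psi_1\cdot\psi_2\circ g_t\,dm\Big|&\le\int_0^T\Big|\int\psi_1^u\cdot\psi_2\circ g_{t-u}\,dm\Big|\,du+Ce^{-cT}\|\psi_1\|_\infty\\&\le C\big(e^{CT-ct}+e^{-cT}\big)\|\psi_1\|_\alpha.\end{aligned}$$
Take $T$ to be a small multiple of $t$. This proves (iii). ∎

## 10. Proof that (iii) implies (i)

Here we assume neither SPR nor any of (a), (b), (c).

Let $V^\pm=\{\xi\in\Lambda:\rho(\xi,\xi_\pm)\le r_0/2\}$. As in §3, if $(\eta,\xi)$ and $(\gamma\eta,\gamma\xi)$ both lie in $V^-\times V^+$ and $\tau(\gamma,\xi)$ is large, then $\gamma$ is a letter.

In this section $\chi:\Lambda\times\Lambda\to[0,1]$ denotes a nonzero Lipschitz function supported in $V^-\times V^+$. We take its support close to a pair of points defining a nonperiodic orbit. Then the section $\mathcal S=\{(\eta,\xi,0):\chi(\eta,\xi)>0\}$ injects into $T^1M$, and its return times are so large that every return is given by a letter.

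**A return operator.** Choose $\alpha$ so that $D$ is locally $\alpha$-Hölder and (2) holds for $F$. Let $\beta=\alpha/2$. Let $\mathcal B$ be the Banach space of $\beta$-Hölder maps $\xi\mapsto T_\xi$ from $\Lambda^+$ to $C^\beta(\Lambda^-)^*$ that vanish outside $V^+$. Put $\langle T\rangle=\int T_\xi(1)\,d\sigma(\xi)$. We identify a function $h(\eta,\xi)$ with the family $T_\xi=h(\cdot,\xi)D(\cdot,\xi)\sigma^-$.

Define
$$(K_sT)_\xi=\chi(\cdot,\xi)\sum_ae^{F(a,\xi)-s\tau(a,\xi)}\,(a^{-1})_*T_{a\xi}.$$
By (P3) and the bounded overlap of shadows, $\sum_{t\le|a|\le t+1}e^{F(a,\xi)}\le C$. So $K_s$ is bounded on $\mathcal B$ for $\operatorname{Re}s>0$. Since $D\,\sigma^-\otimes\sigma$ is $\Gamma$-invariant, its action on functions is
$$K_sh(\eta,\xi)=\chi(\eta,\xi)\sum_ae^{-s\tau(a,\xi)}h(a\eta,a\xi).$$
For $h$ vanishing outside $\mathcal S$, this is a sum over all earlier visits to $\mathcal S$.

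Let $\omega_1$ be a smooth probability density supported in $[0,1]$, and let $\omega=\omega_1*\omega_1$. Define $K^t$ like $K_s$, with $\omega(t-\tau)$ in place of $e^{-s\tau}$. We claim that
$$\|K^tT-\langle T\rangle\chi\|_{\mathcal B}\le Ce^{-ct}\|T\|_{\mathcal B}.\tag{16}$$

Assume $\|T\|_{\mathcal B}\le1$, and put $f(\xi)=T_\xi(1)$. By (G1), replacing $(a^{-1})_*T_{a\xi}$ with $f(a\xi_+)\,\delta_{a^{-1}\xi_-}$ changes $K^tT$ by $O(e^{-\beta t})$ in $\mathcal B$. Test the result against a function $\vartheta$ with $\|\vartheta\|_\beta\le1$. This gives
$$\Sigma_t(\xi)=\sum_ae^{F(a,\xi)}\,\omega(t-\tau(a,\xi))\,f(a\xi_+)\,\vartheta(a^{-1}\xi_-)\,\chi(a^{-1}\xi_-,\xi).$$
These functions are bounded in $C^\alpha$. By interpolation, it suffices to prove that, uniformly in $\xi$,
$$\Sigma_t(\xi)=\langle T\rangle\int\vartheta\,\chi(\cdot,\xi)D(\cdot,\xi)\,d\sigma^-+O(e^{-ct}).\tag{17}$$

Fix $\xi$. Choose Lipschitz functions $\pi_\pm$ supported in $V^\pm$, with $\sigma^-(\pi_-)=\sigma(\pi_+)=1$. In Hopf coordinates put
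$$\psi_1(\eta,\zeta,u)=\frac{\pi_-(\eta)f(\zeta)}{D(\eta,\zeta)}\,\omega_1(-u),$$
$$\psi_2(\eta,\zeta,u)=\pi_+(\zeta)\,\vartheta(\eta)\,\chi(\eta,\xi)\,\frac{D(\eta,\xi)}{D(\eta,\zeta)}\,\omega_1\Big(u+2\log\frac{\rho(\eta,\zeta)}{\rho(\eta,\xi)}\Big).$$
Sum each function over $\Gamma$ and extend it from $\Omega$ to $T^1M$. This gives observables with uniformly bounded Hölder norms. The product of their means is the main term of (17). For large $t$, their correlation is
$$\sum_a\int\pi_-(\eta)f(a\zeta)\,\omega_1(-u)\,\psi_2\big(a^{-1}\eta,\zeta,u+t-\tau(a,\zeta)\big)\,e^{F(a,\zeta)}\,d\sigma^-(\eta)\,d\sigma(\zeta)\,du.$$

Invariance of $D\,\sigma^-\otimes\sigma$ shows that $e^{F(a,\zeta)}D(\eta,a\zeta)/D(a^{-1}\eta,\zeta)$ does not depend on $\zeta$. Together with (G1), this gives
$$e^{F(a,\zeta)}\frac{D(a^{-1}\eta,\xi)}{D(a^{-1}\eta,\zeta)}=e^{F(a,\xi)}\big(1+O(e^{-\alpha|a|})\big).$$
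The formula for $\tau$ gives
$$\tau(a,\zeta)-2\log\frac{\rho(a^{-1}\eta,\zeta)}{\rho(a^{-1}\eta,\xi)}=\tau(a,\xi)+O(e^{-|a|}).$$
So the correlation equals $\Sigma_t(\xi)+O(e^{-\beta t})$. Now (iii) yields (17), and hence (16).

Since $\int_0^\infty e^{-st}K^t\,dt=\hat\omega(s)K_s$, we conclude that
$$K_sT=s^{-1}\langle T\rangle\chi+A_sT,$$
with $A_s$ holomorphic and bounded on a disc $|s|<2s_0$.

**Return times.** Fix $\varepsilon>0$ so small that $\varepsilon\|A_s\|$ is small on this disc and $\varepsilon\|K_s\|<1$ near $s_0$. Then $q(s)=\langle(1+\varepsilon A_s)^{-1}\chi\rangle$ is holomorphic on the disc, and $q(0)\ne0$.

Mark each visit of an orbit to a point $z\in\mathcal S$ independently, with probability $\varepsilon\chi(z)$. Let $z_1,z_2,\dots$ be the visits preceding $z$, at times $-t_1>-t_2>\cdots$. The gaps between consecutive marked visits define a finite positive measure on $(0,\infty)$, with Laplace transform
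$$\Phi(s)=\int\varepsilon\chi(z)\sum_{k\ge1}e^{-st_k}\,\varepsilon\chi(z_k)\prod_{0<l<k}\big(1-\varepsilon\chi(z_l)\big)\,D\,d\sigma^-d\sigma.$$
For $s$ near $s_0$, expanding the product gives
$$\Phi(s)=\varepsilon\sum_{n\ge1}(-1)^{n-1}\big\langle(\varepsilon K_s)^n\chi\big\rangle=\varepsilon\langle\chi\rangle-\frac{\varepsilon s\,q(s)}{s+\varepsilon q(s)}.$$
The right side is meromorphic on the disc and holomorphic at $0$. By Landau's theorem, the Laplace transform of a positive measure is singular at its abscissa of convergence. So the gap measure has an exponential moment.

By ergodicity, almost every orbit has marked visits in both time directions. By Kac's formula, the probability of no marked visit in an interval of length $t$ is the integral of $(u-t)^+$ against the gap measure, which is $O(e^{-ct})$. The same bound therefore holds for the measure of the vectors that miss $\mathcal S$ during such an interval. By (P4), $F$ is SPR. This completes the proof of Theorem A. ∎

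## 11. Proof of Corollary B

If $M$ has finite volume, then $\Lambda=\partial X$. The geometric potential $F^{su}$ is bounded and Hölder, and the normalized Liouville measure is its equilibrium state ([PPS, Chapter 7] and [R]).

Outside a large compact set, $M$ is a finite union of cusps, each a quotient of a horoball. The part of a cusp at depth greater than $t$ has volume $O(e^{-t})$. A geodesic that stays in a horoball during $[1,T]$ is at depth at least $T/2-C$ at time $T/2$. By invariance, the set of such vectors has Liouville measure $O(e^{-T/2})$. So $F^{su}$ is SPR by (P4), and case (a) of Theorem A applies. ∎
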